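\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{question*}{Question}
\newtheorem*{definition*}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\sq}{\textsc{Squares}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
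\DeclareMathOperator{\ab}{ab}


\begin{document}
\title[Squares in arithmetic progressions]{The exponent in Rudin's problem on squares in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rudin conjectured in 1960 that an arithmetic progression of length $N$ contains $O(\sqrt N)$ perfect squares. Since 2002 the best unconditional estimate has been $N^{3/5+o(1)}$, due to Bombieri and Zannier.

We prove a bound of $O(\sqrt N\log\log N)$. This shows that the true exponent is $\frac12$, and gives the conjecture up to a factor of $\log\log N$. We also show that for even $k$ the number of $k$-th powers in the progression is at most $N^{1/\tau(k)+o(1)}$, where $\tau$ is the divisor function.

The proof rests on a study of the translates of seven integers into the squares. To each translate we attach a Prym variety, whose bad primes are controlled by the positions of the seven terms in the progression. Its Galois representation prevents the common difference from being divisible by almost all small primes, and this makes the problem accessible to sieve methods.
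\end{abstract}

\maketitle

\section{Introduction}

\subsection{Squares in a progression}
Let $\sq=\{1,4,9,\ldots\}$, and let
\[
Q(N)=\max_{a\in\Z,\ q\geq1}\#\{0\leq n<N: a+qn\in\sq\}
\]
be the largest number of squares in an arithmetic progression of $N$ integers. The progression $1,2,\ldots,N$ gives $Q(N)\geq\lfloor\sqrt N\rfloor$. In his work on trigonometric series with gaps, Rudin proposed that no progression does substantially better.

\begin{conjecture*}[Rudin \cite{Rudin}]
$Q(N)=O(\sqrt N)$.
\end{conjecture*}

The weaker statement $Q(N)=o(N)$, conjectured by Erd\H{o}s, was proved by Szemer\'edi \cite{Sz}. Bombieri, Granville and Pintz \cite{BGP} obtained the first power saving, $Q(N)\leq N^{2/3}(\log N)^{O(1)}$, by counting rational points on curves of genus $5$. Bombieri and Zannier \cite{BZ} used elliptic curves instead and reached $N^{3/5}(\log N)^{O(1)}$, which has remained the best unconditional bound. The exponent $\frac12$ is known when $q$ has a bounded number of divisors \cite{BD} or is at most a fixed power of $N$ \cite{Nov}. Very recently, Kravatskiy \cite{Kra} derived Rudin's conjecture from the $abc$ conjecture. We refer to \cite{CG} for the many connections of this problem with harmonic analysis and additive combinatorics.

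Our main result determines the exponent, with no hypothesis and no restriction on the progression.

\begin{maintheorem}\label{thm-squares}
We have $Q(N)=O(\sqrt N\log\log N)$. In particular, $Q(N)=N^{1/2+o(1)}$.
\end{maintheorem}

We do not remove the factor $\log\log N$; its source is discussed in Section~\ref{sec:conclusion}.

\subsection{Higher powers}
Define $Q_k(N)$ in the same way, with the $k$-th powers of the positive integers in place of the squares. One expects $Q_k(N)$ to have order $N^{1/k}$. For $k\geq4$ the method of \cite{BGP} stops at the exponent $\frac12$. Smaller exponents were obtained by Shkredov and Solymosi \cite{SS} under a uniformity conjecture for rational points, and by Croot, Mao and Yip \cite{CMY} under the $abc$ conjecture. For even $k\geq4$ we pass below $\frac12$ unconditionally. Let $\tau(k)$ be the number of divisors of $k$.

\begin{maintheorem}\label{thm-powers}
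For every fixed even $k$ we have $Q_k(N)\leq N^{1/\tau(k)}(\log N)^{O(1)}$.
\end{maintheorem}

For instance, a progression of length $N$ contains at most $N^{1/3+o(1)}$ fourth powers and at most $N^{1/4+o(1)}$ sixth powers.

\subsection{Translates into the squares and the primes dividing the difference}
If an odd prime $p$ does not divide $q$, then the indices $n$ with $a+qn\in\sq$ miss about half of the residue classes modulo $p$. The large sieve therefore gives a bound close to $\sqrt N$, as long as few small primes divide $q$. The well-known difficulty is that $q$ is unbounded, and may be a multiple of every prime up to $N$. We will show that this cannot happen in a progression which is rich in squares.

Our starting point is an idea used by Alon, Angel, Benjamini and Lubetzky \cite{AABL} in their study of sums and products along a matching. They view a translate of a fixed small set into the squares as a rational point on a curve, which has genus greater than $1$ once the set has four elements, and transfer the scarcity of such points to a large configuration by averaging over its small subsets. Closely related curves appear earlier in \cite{BGP}. In \cite{AABL} the scarcity comes from the Bombieri--Lang conjecture, through \cite{CHM}. Here we do not count the translates. Instead, we show that even one translate of seven integers imposes a constraint on the primes dividing $q$.

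\begin{maintheorem}\label{thm-seven}
There are absolute constants $C_0,d_0\geq2$ with the following property. Let $n_1,\ldots,n_7\in\{0,\ldots,N-1\}$ be distinct, and put $R=2\prod_{i<j}|n_i-n_j|$. Let $a,q$ be coprime positive integers such that $a+qn_i\in\sq$ for all $i$. Then at least one of the following holds:
\begin{enumerate}
\item\label{item-small} $q\leq N^{C_0}$.
\item\label{item-field} There are a Galois extension $K/\Q$ of degree at most $d_0$, unramified at all primes $p\nmid R$, and a conjugacy class $\mathcal C\subset\Gal(K/\Q)$, such that no prime $p\nmid R$ with $\Frob_p\in\mathcal C$ divides $q$.
\end{enumerate}
\end{maintheorem}

The proof follows the pattern of Faltings' proof of the Mordell conjecture \cite{Fal}. As in Parshin's construction \cite{Par}, we attach to the translate an abelian variety with controlled bad reduction. We then compare it with the variety attached to the constant progression, using a finiteness lemma of Faltings (the basis of the Faltings--Serre method) and the isogeny estimates of Masser and W\"ustholz \cite{MW}. These tools have been combined before in work towards an algorithmic Mordell theorem; see, e.g., \cite{AL}.

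We apply Theorem~\ref{thm-seven} to seven random indices of squares. For the averaging to work, the indices should not concentrate in a residue class.

\begin{definition*}[Spread sets]
Let $0<\alpha\leq\frac12$. A nonempty set $S\subset\{0,\ldots,N-1\}$ is \emph{$\alpha$-spread} if, for every $1\leq m\leq N$, each residue class modulo $m$ contains at most $2m^{-\alpha}|S|$ elements of $S$.
\end{definition*}

Taking $m=N$ shows that such a set satisfies $|S|\geq N^\alpha/2$. As we will see, it is enough to prove Theorems~\ref{thm-squares} and~\ref{thm-powers} for spread sets of indices, and for these the next theorem removes the obstacle to sieving.

\begin{maintheorem}\label{thm-primes}
Fix $0<\alpha\leq\frac12$ and let $N$ be sufficiently large. Let $S\subset\{0,\ldots,N-1\}$ be $\alpha$-spread, and let $a,q$ be coprime positive integers with $a+qS\subset\sq$. Then
\[
\#\{p\leq y: p\mbox{ is an odd prime dividing }q\}\leq y^{1-\alpha/100}
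\]
for all $(\log N)^{200/\alpha}\leq y\leq N$.
\end{maintheorem}

\subsection{Organization}
Section~\ref{sec:sieve} deduces Theorems~\ref{thm-squares} and~\ref{thm-powers} from Theorem~\ref{thm-primes}. Section~\ref{sec:seven} is devoted to translates of seven integers, and contains the proof of Theorem~\ref{thm-seven}. Theorem~\ref{thm-primes} is then proved in two steps: Section~\ref{sec:chebotarev} shows that a positive proportion of the primes up to $N^{\alpha/2}$ do not divide $q$, and Section~\ref{sec:cycles} upgrades this to almost all primes by averaging over four-cycles. Open problems are collected in Section~\ref{sec:conclusion}.

Throughout, $p$ and $p'$ denote primes. Implied constants, $o(1)$ terms and the meaning of ``large $N$'' may depend on $\alpha$ and $k$, but never on $a$, $q$ or $S$.

\section{Upper bounds for the number of powers}\label{sec:sieve}

Here we assume Theorem~\ref{thm-primes} and derive the first two theorems from it. The following lemma supplies the spread sets.

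\begin{lemma}\label{lem-extremal}
Let $k\geq2$ and $0<\alpha\leq\frac12$, and let $L$ be a positive nondecreasing function. Suppose that $Q_k(M)/(M^\alpha L(M))$ attains its maximum over $1\leq M\leq N$ at $M=N$. Then there are coprime positive integers $a,q$ and an $\alpha$-spread set $S\subset\{0,\ldots,N-1\}$ of size $Q_k(N)$, such that $a+qS$ consists of $k$-th powers.
\end{lemma}

\begin{proof}
Some progression of length $N$ with $Q_k(N)$ positive $k$-th powers begins with one of them, since we may shift any extremal progression. Among these progressions choose one, $(a+qn)_{0\leq n<N}$, with the least difference $q$, and let $S$ be the set of indices of its $k$-th powers.

Suppose that $p$ divides both $a$ and $q$, and put $e=\min\{\ord_p q,k\}$. Every $k$-th power in the progression, including $a$, is divisible by $p^k$. Hence every $n\in S$ is divisible by $p^{k-e}$. Dividing the powers by $p^k$ places them among the first $N$ terms of the progression with initial term $a/p^k$ and difference $q/p^e$. This contradicts the choice of $q$, so $\gcd(a,q)=1$.

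Finally, the indices in one residue class modulo $m\leq N$ correspond to a progression of length at most $M=\lceil N/m\rceil\leq 2N/m$. By the assumption on $N$, the number of elements of $S$ in this class is at most
\[
Q_k(M)\leq (M/N)^\alpha Q_k(N)\leq 2m^{-\alpha}|S|. \qedhere
\]
\end{proof}

If $Q_k(N)/(N^\alpha L(N))$ is unbounded, then it tends to infinity along the values of $N$ to which the lemma applies. Thus, to prove that $Q_k(N)\ll N^\alpha L(N)$, it suffices to prove that $|S|\ll N^\alpha L(N)$ when $N$ is large and $a,q,S$ are as in the lemma.

\subsection{Squares: proof of Theorem~\ref{thm-squares}}
Take $k=2$, $\alpha=\frac12$ and $L(N)=\log\log(16N)$. For each odd $p\nmid q$, the set $S$ misses at least $(p-1)/2$ classes modulo $p$. The large sieve \cite[Chapter 7]{IK} gives
\begin{equation}\label{eq-large-sieve}
|S|\leq 2N\Big/\sum_{m}\prod_{p\mid m}\frac{p-1}{p+1},
\end{equation}
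where $m$ runs over the squarefree integers up to $\sqrt N$ that are coprime to $2q$.

Put $y_0=(\log N)^{400}$. By the standard lower bound for sifted integers, the number of $m\leq\sqrt N$ with no prime factor up to $y_0$ is $\gg\sqrt N/\log y_0$. At most $O(\sqrt N/y_0)$ of these are not squarefree. By Theorem~\ref{thm-primes} and partial summation, the number of those sharing a prime factor with $q$ is at most
\[
\sqrt N\sum_{\substack{y_0<p\leq N\\ p\mid q}}\frac1p\ll\sqrt N\,y_0^{-1/200}=\frac{\sqrt N}{(\log N)^2}.
\]
Each remaining $m$ contributes at least $(1-2/y_0)^{\log N}\geq\frac12$ to the sum in \eqref{eq-large-sieve}. This sum is therefore $\gg\sqrt N/\log\log N$, and $|S|\ll\sqrt N\log\log N$. \qed

\subsection{Even powers: proof of Theorem~\ref{thm-powers}}
Take $\alpha=1/\tau(k)$ and $L(N)=(\log 2N)^C$, with $C=C(k)$ large. As $k$ is even, Theorem~\ref{thm-primes} applies to $S$, and yields
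\begin{equation}\label{eq-logp-sum}
\sum_{p\leq N,\ p\mid q}\frac{\log p}{p}\ll\log\log N.
\end{equation}
For $p\nmid q$, the set $S$ occupies at most $\nu(p)=1+(p-1)/\gcd(k,p-1)$ classes modulo $p$. Gallagher's larger sieve \cite{Gal} states that
\begin{equation}\label{eq-larger-sieve}
|S|\leq\sum_{p\leq X,\ p\nmid q}\log p\Big/\Big(\sum_{p\leq X,\ p\nmid q}\frac{\log p}{\nu(p)}-\log N\Big)
\end{equation}
whenever the denominator is positive. Now $\gcd(k,p-1)$ is the sum of $\varphi(e)$ over those $e\mid k$ for which $p\equiv1\pmod e$. Hence, by Mertens' estimate in progressions,
\[
\sum_{p\leq X}\frac{\log p}{\nu(p)}=\sum_{e\mid k}\varphi(e)\sum_{\substack{p\leq X\\ p\equiv1\ (\mathrm{mod}\ e)}}\frac{\log p}{p}+O(1)=\tau(k)\log X+O(1).
\]
Choose $X=N^{1/\tau(k)}L(N)\leq N$. By \eqref{eq-logp-sum}, the denominator in \eqref{eq-larger-sieve} is at least $1$ if $C$ is large enough, and so $|S|\ll X$. \qed

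\section{Translates of seven integers and Prym varieties}\label{sec:seven}

The goal of this section is Theorem~\ref{thm-seven}. We keep its notation, and all implied constants are absolute.

Let $F(t)$ be a separable polynomial of degree $7$ or $8$, over a field of characteristic other than $2$. We regard it as a binary form of degree $8$, so that it has a simple root at infinity when its degree is $7$. Let $X_F$ and $Y_F$ be the smooth projective curves given by
\[
X_F:\ w^4=F(t),\qquad Y_F:\ z^2=F(t).
\]
Both are totally ramified over the eight roots of $F$ and unramified elsewhere, so their genera are $9$ and $3$. Setting $z=w^2$ gives a double cover $X_F\to Y_F$. Its \emph{Prym variety} $P_F$ is the identity component of the kernel of the norm map $\Jac(X_F)\to\Jac(Y_F)$. It has dimension $6$, and $\Jac(X_F)$ is isogenous to $P_F\times\Jac(Y_F)$. This is the family with eight weights $\frac14$ in the work of Deligne and Mostow \cite{DM}.

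Put $f(t)=\prod_{i=1}^7(t-n_i)$. We will compare the two abelian varieties over $\Q$
\[
A=P_{(a+qt)f(t)}\qquad\mbox{and}\qquad A_0=P_{f(t)}.
\]

\subsection{Reduction modulo primes}
The discriminant of $(a+qt)f(t)$ involves the numbers $a+qn_i$, over whose prime factors we have no control. The point of the construction is that, because these numbers are squares, they create no bad primes for $A$.

\begin{lemma}\label{lem-good}
Both $A$ and $A_0$ have good reduction at every prime $p\nmid R$.
\end{lemma}

\begin{proof}
Note that $p$ is odd. If $F\in\Z[t]$ has eight distinct roots on the projective line modulo $p$, then $X_F$ and $Y_F$ have good reduction, and hence so does $P_F$. This settles the case of $A_0$. Since $\gcd(a,q)=1$, it also settles the case of $A$ when $p$ divides none of the $a+qn_i$, and in particular when $p\mid q$.

Suppose then that $p\mid a+qn_1$, say, so that $p\nmid q$. Write
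\[
a+qn_1=p^{2e}u\quad(e\geq1,\ p\nmid u),\qquad f(t)=(t-n_1)g(t),
\]
and let $F=(a+qt)f(t)$. Modulo $p$, the polynomial $g$ has six distinct roots, none equal to $n_1$, and $F\equiv q(t-n_1)^2g(t)$.

For an abelian variety $B$ over $\Q_p$, let $\ab(B)$ be its abelian rank, that is, the dimension of the largest abelian quotient of the identity component of the special fibre of its N\'eron model. This quantity is invariant under isogeny and additive on products, and it equals $\dim B$ exactly when $B$ has good reduction. For the Jacobian of a curve with a rational point, it is the sum of the geometric genera of the components of the geometric special fibre, in any proper model of the curve that is regular or semistable \cite[Chapter 9]{BLR}. Every normal proper model is dominated by a regular one, so for a normal model this sum is a lower bound. Our two curves have rational points over $t=n_1$.

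The curve $Y_F$ reduces to $z^2=q(t-n_1)^2g(t)$, which is irreducible, has a single node, and has geometric genus $2$. Thus $\ab(\Jac(Y_F))=2$.

For $X_F$ we use two coordinates. In the coordinate $t$ it reduces to
\begin{equation}\label{eq-outer}
w^4=q(t-n_1)^2g(t).
\end{equation}
After the substitution $t=n_1+p^{2e}t_1$, $w=p^ew_1$ and division by $p^{4e}$, it reduces to
\begin{equation}\label{eq-inner}
w_1^4=g(n_1)\,t_1(u+qt_1).
\end{equation}
Both curves are geometrically irreducible, as their right hand sides have simple roots. As covers of the line they have six and two totally ramified points, respectively, and each has two further points of ramification index $2$. By the Riemann--Hurwitz formula their geometric genera are $7$ and $1$.

Take the model of the projective line over $\Z_p$ whose special fibre has two components, with coordinates $t$ and $t_1$, and normalize it in the function field of $X_F$. The special fibre of the resulting model has components birational to \eqref{eq-outer} and to \eqref{eq-inner}. Hence $\ab(\Jac(X_F))\geq8$, and so $\ab(A)\geq8-2=\dim A$.
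\end{proof}

Let $\rho,\rho_0:\Gal(\overline\Q/\Q)\to\mathrm{GL}_{12}(\Z_2)$ be the representations on the $2$-adic Tate modules of $A$ and $A_0$. By the lemma, they are unramified at every $p\nmid R$.

\begin{lemma}\label{lem-trace}
If $p\mid q$ and $p\nmid R$, then $\tr\rho(\Frob_p)=\pm\tr\rho_0(\Frob_p)$.
\end{lemma}

\begin{proof}
All four curves have good reduction at $p$, and $(a+qt)f(t)\equiv af(t)$. For $c\in\F_p^\times$, each of the curves $X_{cf}$ and $Y_{cf}$ over $\F_p$ has exactly one point at infinity. The trace of Frobenius on $P_{cf}$ is therefore
\[
\#Y_{cf}(\F_p)-\#X_{cf}(\F_p)=-\sum_{\psi}\psi(c)\sum_{t\in\F_p}\psi(f(t)),
\]
where $\psi$ runs over the characters of $\F_p^\times$ of order exactly $4$, with $\psi(0)=0$. Either there are no such characters, or there are two conjugate ones. Since $a\equiv a+qn_1$ is a nonzero square modulo $p$, in the latter case both take the same value $\pm1$ at $a$. Now compare $c=a$ with $c=1$.
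\end{proof}

\subsection{Heights}
We next show that the size of $q$ can be read off from $A$. Write $h$ for the logarithmic Weil height, $h_{\mathrm F}$ for the stable Faltings height, and $h^+_{\mathrm F}=\max\{1,h_{\mathrm F}\}$. We use two known facts.

\begin{itemize}
\item An isogeny of degree $\delta$ changes $h_{\mathrm F}$ by at most $\frac12\log\delta$ (see \cite{Fal}).
\item For principally polarized abelian varieties $B$ of a fixed dimension, the projective point $\theta(B)$ formed by the theta constants of level $4$ determines $B$ up to finitely many possibilities, and satisfies $1+h(\theta(B))\asymp h^+_{\mathrm F}(B)$ (see \cite[Corollary 1.3 and Section 2.3]{Paz}).
\end{itemize}

We also need an elementary property of Weil heights.

\begin{observation}\label{obs-height}
Let $\phi,\phi'$ be morphisms from a variety $V$ over $\overline\Q$ to projective spaces. If $\phi$ has finite fibres, then $h\circ\phi'\ll 1+h\circ\phi$ on $V(\overline\Q)$, with a constant depending only on $V,\phi,\phi'$.
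\end{observation}

Indeed, on each irreducible component of $V$, the ratios of the coordinates of $\phi'$ are algebraic over the field generated by those of $\phi$. The height of a root of a polynomial is bounded linearly in terms of the heights of the coefficients, so the inequality holds on a dense open set. The complement is handled by induction on the dimension.

\begin{lemma}\label{lem-height}
We have $h^+_{\mathrm F}(A_0)\ll\log N$ and $\log q\ll h^+_{\mathrm F}(A)+\log N$.
\end{lemma}

\begin{proof}
For this proof treat $\mathbf n=(n_1,\ldots,n_7)$ as a variable. Let $U$ be the open set of points $(x,\mathbf n)$ of affine $8$-space at which the $n_i$ are distinct and all $1+xn_i$ are nonzero. The varieties
\[
A_{x,\mathbf n}=P_{(1+xt)f(t)}
\]
form a polarized abelian scheme over $U$. Over $\overline\Q$ we have $A_0\cong A_{0,\mathbf n}$ and $A\cong A_{q/a,\mathbf n}$. After pulling back to a finite \'etale cover $V\to U$, this scheme is isogenous to a principally polarized one with a theta structure, whose theta constants define a morphism $\theta$ from $V$ to a projective space. By the two facts above,
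\begin{equation}\label{eq-theta}
1+h(\theta(v))\asymp h^+_{\mathrm F}(A_{x,\mathbf n})\qquad\mbox{for $v\in V(\overline\Q)$ lying over $(x,\mathbf n)$}.
\end{equation}
Observation~\ref{obs-height} with $\phi=(x,\mathbf n)$ and $\phi'=\theta$ now gives the first inequality. Since $h(q/a)\geq\log q$, the same observation with $\phi=(\theta,\mathbf n)$ (composed with a Segre embedding) and $\phi'=x$ gives the second, provided that $(\theta,\mathbf n)$ has finite fibres.

Suppose that it does not. Then for some $\mathbf n$ there is a small complex disc of values $x\neq0$, lifted to $V$, on which $\theta$ is constant. The period matrix is holomorphic on this disc and takes only countably many values, so it is constant. Thus the holomorphic differentials of $A_{x,\mathbf n}$ span a subspace of its first cohomology that does not vary with $x$.

Put $F=(1+xt)f(t)$. On $X_F$ these differentials have the basis
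\[
\omega=\frac{dt}{w},\qquad \frac{t^j\,dt}{w^3}\quad(0\leq j\leq4).
\]
The automorphism $w\mapsto\sqrt{-1}\,w$ multiplies $\omega$ by $-\sqrt{-1}$ and the other five by $\sqrt{-1}$. Its eigenspaces in cohomology do not vary with $x$, and therefore neither does the line spanned by the class of $\omega$. Differentiating the periods of $\omega$ at a point $x$ of the disc, we find $c\in\C$ such that all periods of
\[
\partial_x\omega-c\,\omega=\Big(-\frac{t}{4(1+xt)}-c\Big)\frac{dt}{w}
\]
vanish. This differential is then exact. Projecting a primitive to the relevant eigenspace, we may take it to be $r(t)/w$ with $r\in\C(t)$, which means that
\begin{equation}\label{eq-ode}
r'-\frac{F'}{4F}\,r=-\frac{t}{4(1+xt)}-c.
\end{equation}
The right hand side is nonzero and bounded at infinity, and its only pole is a simple one at $-1/x$. A pole of $r$ of order $j\geq1$ at a finite point would give the left hand side a pole of order $j+1$. Hence $r$ is a nonzero polynomial. As the left hand side has no pole at $n_i$, we get $r(n_i)=0$ for all $i$, so $\deg r\geq7$. But then the left hand side is asymptotic to $(\deg r-2)\,r(t)/t$ as $t\to\infty$, and is unbounded. This contradiction finishes the proof.
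\end{proof}

\subsection{Comparing the two representations: proof of Theorem~\ref{thm-seven}}
We rely on the following two deep results, the second in the form given by Gaudron and R\'emond.

\begin{theorem}[Faltings \cite{Fal}]\label{thm-faltings}
Let $B,B'$ be abelian varieties over a number field $L$. If the representations of $\Gal(\overline\Q/L)$ on their $2$-adic Tate modules have equal traces, then $B$ and $B'$ are isogenous over $L$.
\end{theorem}

\begin{theorem}[Masser--W\"ustholz \cite{MW}, Gaudron--R\'emond \cite{GR}]\label{thm-isogeny}
If $B,B'$ are isogenous over a number field $L$, then there is an isogeny $B\to B'$ of degree at most $C\,h^+_{\mathrm F}(B)^C$, where $C$ depends only on $\dim B$ and $[L:\Q]$.
\end{theorem}

For $\sigma\in\Gal(\overline\Q/\Q)$ define
\[
\lambda(\sigma)=(\tr\rho(\sigma))^2-(\tr\rho_0(\sigma))^2.
\]

Assume first that $\lambda$ vanishes identically. Let $L$ be the field generated by the $16$-torsion points of $A$ and $A_0$; its degree is bounded by an absolute constant. For $\sigma\in\Gal(\overline\Q/L)$ both traces are congruent to $12$ modulo $16$. Their sum is thus nonzero, and so they are equal. By Theorem~\ref{thm-faltings}, the varieties $A_0$ and $A$ are isogenous over $L$. Theorem~\ref{thm-isogeny} and the first part of Lemma~\ref{lem-height} give
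\[
h^+_{\mathrm F}(A)\ll h^+_{\mathrm F}(A_0)\ll\log N.
\]
By the second part of that lemma, $\log q\ll\log N$, which is Item~\eqref{item-small}.

Now assume that $\lambda$ does not vanish identically. We follow the argument from the proof of \cite[Satz 5]{Fal}. Consider the homomorphism
\[
\Phi(\sigma)=\big(\rho(\sigma)\otimes\rho(\sigma),\ \rho_0(\sigma)\otimes\rho_0(\sigma)\big)
\]
into pairs of $144\times144$ matrices over $\Z_2$, and let $\Lambda$ be the $\Z_2$-span of its image. Then $\Lambda$ is a ring, and is a free $\Z_2$-module of rank at most $2\cdot144^2$. Reducing $\Phi$ modulo $2\Lambda$ gives a continuous homomorphism to the finite group $(\Lambda/2\Lambda)^\times$. Let $K$ be the fixed field of its kernel. It is Galois over $\Q$, has degree at most $d_0=2^{2\cdot144^2}$, and by Lemma~\ref{lem-good} it is unramified at all $p\nmid R$.

The difference of the traces of the two matrices is a linear form on $\Lambda$, which takes the value $\lambda(\sigma)$ at $\Phi(\sigma)$. Its image is $2^b\Z_2$ for some $b\geq0$. Consequently, $\lambda(\sigma)$ modulo $2^{b+1}$ depends only on the image of $\sigma$ in $\Gal(K/\Q)$, and defines a class function on this group. As the $\Phi(\sigma)$ span $\Lambda$, this function is nonzero on some conjugacy class $\mathcal C$. If $p\nmid R$ and $\Frob_p\in\mathcal C$, then $\lambda(\Frob_p)\neq0$, and so $p\nmid q$ by Lemma~\ref{lem-trace}. This is Item~\eqref{item-field}. \qed

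\section{Many small primes do not divide the difference}\label{sec:chebotarev}

In this section and the next, $\alpha,N,S,a,q$ are as in Theorem~\ref{thm-primes}.

The discriminant of the field $K$ in Theorem~\ref{thm-seven} may be a large power of $N$, whereas we need primes that are smaller than $N$. For an individual field, the Chebotarev density theorem is not known in this range. It is known for almost all fields, by a line of work that includes \cite{PTW,LOTZ,LOS}, and we will choose the seven indices so as to avoid the exceptions. Write $\Delta_K$ for the absolute value of the discriminant of $K$.

\begin{theorem}[Lemke Oliver--Smith {\cite[Definition 1.8 and Theorem 1.9]{LOS}}]\label{thm-LOS}
For every $d\geq2$ and $0<\epsilon<1$ there are a constant $c>0$ and a family $\mathcal E$ of Galois extensions of $\Q$ of degree at most $d$ such that:
\begin{enumerate}
\item The number of $K\in\mathcal E$ with $\Delta_K\leq\Delta$ is $O_{d,\epsilon}(\Delta^{2\epsilon})$.
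\item If $K\neq\Q$ is a Galois extension of degree at most $d$ that is not in $\mathcal E$, and $\chi$ is a faithful irreducible character of $\Gal(K/\Q)$, then
\[
\Big|\sum_{p\leq y,\ p\nmid\Delta_K}\chi(\Frob_p)\Big|\leq\frac{y}{\log y}\,e^{-c\sqrt{\log y}}
\quad\mbox{ for all }y\geq(\log\Delta_K)^{2+d/(2\epsilon)}.
\]
\end{enumerate}
\end{theorem}

We apply this with $d=d_0$ and $\epsilon=\alpha/(88d_0)$. Recall (see \cite[Section 1]{Serre}) that a Galois extension $K/\Q$ of degree at most $d_0$ satisfies
\begin{equation}\label{eq-disc}
\Delta_K\leq\big(d_0\rad(\Delta_K)\big)^{d_0},
\end{equation}
where $\rad(m)$ is the product of the primes dividing $m$.

\begin{lemma}\label{lem-tuple}
There is a constant $\Delta_0=\Delta_0(\alpha)$ such that, for large $N$, one can find distinct $n_1,\ldots,n_7\in S$ with the following property: every $K\in\mathcal E$ that is unramified outside the primes dividing $R=2\prod_{i<j}|n_i-n_j|$ has $\Delta_K\leq\Delta_0$.
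\end{lemma}

\begin{proof}
Choose $n_1,\ldots,n_7\in S$ uniformly and independently, and let $m$ be squarefree. If $R\neq0$ and $m\mid R$, then one of the $21$ differences is divisible by a divisor $m'$ of $m$ with $(m/2)^{1/21}\leq m'\leq N$. Since $S$ is $\alpha$-spread,
\[
\P(R\neq0,\ m\mid R)\leq 42\,\tau(m)\,(m/2)^{-\alpha/21}\ll m^{-\alpha/22}.
\]
For $m=\rad(\Delta_K)$ with $K\in\mathcal E$, this is $O(\Delta_K^{-4\epsilon})$ by \eqref{eq-disc}. The series $\sum_{K\in\mathcal E}\Delta_K^{-4\epsilon}$ converges, by the first part of Theorem~\ref{thm-LOS}. We may therefore choose $\Delta_0$ so that the above probabilities, summed over all $K\in\mathcal E$ with $\Delta_K>\Delta_0$, total at most $\frac12$. As $\P(R=0)\leq21/|S|=o(1)$, a suitable choice exists.
\end{proof}

\begin{lemma}\label{lem-proportion}
Let $y=N^{\alpha/2}$. The number of odd primes $p\leq y$ that do not divide $q$ is $\gg y/\log N$.
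\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm-seven} to the indices given by Lemma~\ref{lem-tuple}. If $q\leq N^{C_0}$, then $q$ has $O(\log N)$ prime factors and the claim is clear. Otherwise we obtain a field $K$ and a class $\mathcal C$.

Each nontrivial irreducible character $\chi$ of $\Gal(K/\Q)$ is a faithful character of $\Gal(K_\chi/\Q)$ for some Galois subfield $K_\chi\neq\Q$. This subfield is unramified outside the primes dividing $R\leq2N^{21}$, so $\log\Delta_{K_\chi}\ll\log N$ by \eqref{eq-disc}. We claim that
\[
\sum_{p\leq y,\ p\nmid R}\chi(\Frob_p)=o(y/\log y).
\]
The $O(\log N)$ primes dividing $R$ are negligible here. If $K_\chi\notin\mathcal E$, the claim follows from Theorem~\ref{thm-LOS}. If $K_\chi\in\mathcal E$, then $K_\chi$ is one of the finitely many fields with discriminant at most $\Delta_0$, and it follows from the ordinary Chebotarev theorem.

By orthogonality of characters, the number of primes $p\leq y$ with $p\nmid R$ and $\Frob_p\in\mathcal C$ is at least $(1/d_0-o(1))\,y/\log y$. All of them are odd, and none of them divides $q$.
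\end{proof}

\section{Sums of square roots along a four-cycle}\label{sec:cycles}

It remains to pass from Lemma~\ref{lem-proportion} to Theorem~\ref{thm-primes}. Choose $n_1,n_2,n_3,n_4\in S$ uniformly and independently, with subscripts read modulo $4$. Let $u_i=\sqrt{a+qn_i}$, a positive integer, and define
\[
W=(u_1+u_2)(u_2+u_3)(u_3+u_4)(u_4+u_1),\qquad T=\prod_{i=1}^4|n_i-n_{i+1}|.
\]
Let $D$ be the squarefree integer for which $W/D$ is a square. Note that $\P(T=0)\leq4/|S|=o(1)$.

We will see that $D$ is small, and is biased towards being a quadratic residue modulo each prime dividing $q$. On the other hand, the primes that do not divide $q$ force $D$ to take many different values. If $q$ had many small prime factors, these two facts would contradict the large sieve.

\subsection{The primes dividing the difference}

\begin{observation}\label{obs-D}
Suppose that $T\neq0$. Then every prime factor of $W$ divides $qT$, and $D\mid2T$. In particular, $D\leq2N^4$.
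\end{observation}

The first assertion follows from the identity
\[
(u_i+u_{i+1})(u_i-u_{i+1})=q(n_i-n_{i+1}).
\]
For the second, we must check that $\ord_pW$ is even when $p\mid q$ and $p\nmid2T$. Fix a square root $b$ of $a$ modulo $p$. Then $b\not\equiv0$ and $u_i\equiv\pm b$ for each $i$, so $p$ divides exactly one of the two factors on the left of the identity. Hence $\ord_p(u_i+u_{i+1})$ equals $\ord_pq$ if the signs of $u_i$ and $u_{i+1}$ differ, and is $0$ otherwise. The number of sign changes around a cycle is even, which gives the claim.

For an odd prime $p$ and a positive integer $m$, let $\chi_p(m)\in\{\pm1\}$ be the Legendre symbol of $m/p^{\ord_pm}$ modulo $p$. This function is completely multiplicative, so $\chi_p(W)=\chi_p(D)$.

\begin{lemma}\label{lem-bias}
For every odd prime $p\mid q$ we have $\E\,\chi_p(W)\geq\frac1{16}$.
\end{lemma}

\begin{proof}
Let $M$ be the real symmetric matrix indexed by $S$, with entries
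\[
M_{m,n}=\chi_p\big(\sqrt{a+qm}+\sqrt{a+qn}\big).
\]
Then $\E\,\chi_p(W)=\tr(M^4)/|S|^4$. The integers $\sqrt{a+qn}$ lie in two nonzero classes modulo $p$, so they are all congruent on some $S'\subset S$ with $|S'|\geq|S|/2$. On $S'\times S'$ the matrix $M$ is constant, and hence $M$ has an eigenvalue of absolute value at least $|S'|$. Thus $\tr(M^4)\geq|S|^4/16$.
\end{proof}

\subsection{The primes not dividing the difference}
The next lemma is an application of Heath-Brown's square sieve \cite{HB}.

\begin{lemma}\label{lem-atoms}
For large $N$ and every squarefree $s$, we have $\P(T\neq0,\ D=s)\leq N^{-\alpha/3}$.
\end{lemma}

\begin{proof}
Let $y=N^{\alpha/2}$, and let $\mathcal P$ be the set of odd primes up to $y$ that do not divide $q$. By Lemma~\ref{lem-proportion}, $|\mathcal P|\gg y/\log N$. Put
\[
Z=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\leg{sW}{p}.
\]
If $T\neq0$ and $D=s$, then $sW$ is a square, and by Observation~\ref{obs-D} it is divisible by only $O(\log N)$ primes of $\mathcal P$. In this case $Z\geq\frac12$. The probability in question is thus at most $4\,\E Z^2$.

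Let $r=pp'$ for distinct $p,p'\in\mathcal P$. The Jacobi symbol modulo $r$ is a primitive character, so its Gauss sums have absolute value at most $\sqrt r$. Hence the matrix with entries $\leg{x+x'}{r}$, for $x,x'\in\Z/r\Z$, has operator norm at most $\sqrt r$. Let $\mu$ be the distribution of $u_1$ modulo $r$. Given $n_3$ and $n_4$, the conditional expectation of $\leg Wr$ has the form
\[
\sum_{x,x'\bmod r}\beta(x)\mu(x)\,\beta'(x')\mu(x')\leg{x+x'}{r}\qquad\mbox{with }|\beta|,|\beta'|\leq1.
\]
Since $r$ is coprime to $q$, the congruence $u_1\equiv u_2\pmod r$ implies $n_1\equiv n_2\pmod r$. Therefore
\[
\Big|\E\leg Wr\Big|\leq\sqrt r\sum_{x}\mu(x)^2\leq y\,\P(r\mid n_1-n_2).
\]
A nonzero difference $n_1-n_2$ has at most $\log_2N$ prime factors, and $\P(n_1=n_2)=1/|S|$. Summing over $p$ and $p'$, we obtain
\[
\E Z^2\leq\frac1{|\mathcal P|}+\frac{y}{|S|}+\frac{y(\log_2N)^2}{|\mathcal P|^2}\ll N^{-\alpha/2}(\log N)^4,
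\]
where we used $|S|\geq N^\alpha/2$. The lemma follows.
\end{proof}

\subsection{Amplification: proof of Theorem~\ref{thm-primes}}
Put $\eta=\alpha/100$, let $(\log N)^{2/\eta}\leq y\leq N$, and let $\mathcal B$ be the set of odd primes up to $y$ that divide $q$. Assume for a contradiction that $|\mathcal B|>y^{1-\eta}$.

By Lemma~\ref{lem-bias}, the random variable $|\mathcal B|^{-1}\sum_{p\in\mathcal B}\chi_p(D)$ has mean at least $\frac1{16}$. It never exceeds $1$, so it is at least $\frac1{32}$ with probability at least $\frac1{32}$. If moreover $T\neq0$, then $D\leq2N^4$, and $\chi_p(D)=\leg Dp$ for all but $O(\log N)=o(|\mathcal B|)$ primes. Hence, with probability at least $\frac1{40}$, we have $T\neq0$ and $D$ belongs to
\[
\mathcal D=\Big\{1\leq s\leq2N^4:\ s\mbox{ is squarefree and }\sum_{p\in\mathcal B}\leg sp\geq\frac{|\mathcal B|}{40}\Big\}.
\]
Lemma~\ref{lem-atoms} then gives
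\begin{equation}\label{eq-D-lower}
|\mathcal D|\geq N^{\alpha/3}/40.
\end{equation}

We bound $|\mathcal D|$ from above by taking a high moment, a device going back to Linnik's work on the least quadratic nonresidue. For $s\in\mathcal D$ let $\psi_s$ be the primitive Dirichlet character with $\psi_s(p)=\leg sp$ for all odd $p$. These characters are distinct, and their conductors are at most $8N^4$. By the multiplicative large sieve \cite[Chapter 7]{IK}, any complex numbers $b_m$ satisfy
\begin{equation}\label{eq-mult-sieve}
\sum_{s\in\mathcal D}\Big|\sum_{m\leq X}b_m\psi_s(m)\Big|^2\leq(X+64N^8)\sum_{m\leq X}|b_m|^2.
\end{equation}
Let $j$ be the least integer with $y^j\geq N^9$, so that $y^j\leq N^{10}$ and $j\leq10\log N$. Take $X=y^j$, and let $b_m$ be the number of ways to write $m$ as an ordered product of $j$ primes from $\mathcal B$. Then $b_m\leq j^j$ and $\sum_mb_m=|\mathcal B|^j$, so \eqref{eq-mult-sieve} yields
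\[
|\mathcal D|\,(|\mathcal B|/40)^{2j}\leq2y^jj^j|\mathcal B|^j.
\]
For large $N$ we have $1600j\leq(\log N)^2\leq y^\eta$. Consequently,
\[
|\mathcal D|\leq2\Big(\frac{1600\,j\,y}{|\mathcal B|}\Big)^j\leq2y^{2\eta j}\leq2N^{20\eta}=2N^{\alpha/5},
\]
which contradicts \eqref{eq-D-lower}. This establishes Theorem~\ref{thm-primes}, and with it Theorems~\ref{thm-squares} and~\ref{thm-powers}. \qed

\section{Concluding remarks and open problems}\label{sec:conclusion}

The factor $\log\log N$ in Theorem~\ref{thm-squares} has a single source. Theorem~\ref{thm-primes} says nothing about primes below a fixed power of $\log N$, and if all of them divide $q$, then the sum in \eqref{eq-large-sieve} loses exactly this factor. Removing it would prove Rudin's conjecture in its original form, which remains open.

For higher powers, the exponent $1/\tau(k)$ in Theorem~\ref{thm-powers} is what the larger sieve gives when no prime divides $q$, so reaching $1/k$ calls for a different final step. We have not treated odd $k$. For an odd prime $\ell\mid k$, the cyclic covers of the line of degree $\ell$ seem to be the natural substitute for the curves of Section~\ref{sec:seven}.

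Finally, we do not know whether the second alternative in Theorem~\ref{thm-seven} is ever needed.

\begin{question*}
Is there an absolute constant $C$ such that $q\leq N^C$ whenever $a,q$ are coprime positive integers and seven of the numbers $a,a+q,\ldots,a+(N-1)q$ are squares?
\end{question*}

A positive answer would imply $Q(N)=O(\sqrt N)$, by counting the square roots of $a$ modulo $q$ as in \cite{CG,Kra}.

\end{document}
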